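\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defe}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gad}{G_{\rm ad}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}

\begin{document}

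\title{Automorphisms of character varieties for simple groups of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mapping classes, outer automorphisms of the structure group and central characters act on the character variety of a closed surface. For $SL_2$, March\'e and Simon proved that they account for all its algebraic automorphisms. We prove the same, in genus at least $3$, for $Sp_{2n}$, $Spin_n$ $(n\geq 5)$, $SL_{2n}$, $F_4$, $E_7$ and $E_8$, and we deduce a Torelli type theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 3$ with fundamental group $\pi$. By a classical theorem of Royden \cite{Ro}, every biholomorphism of the Teichm\"uller space of $\Sigma$ comes from a mapping class. Ivanov \cite{Iv} proved the corresponding statement for the complex of curves and the extended mapping class group $\Mod^{\pm}(\Sigma)$.

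Suppose $G$ is a simply connected simple complex algebraic group with centre $Z$. The same question can be asked for the character variety
\[
X(\Sigma,G)=\Hom(\pi,G)/\!\!/G .
\]
A representation can be precomposed with an automorphism of $\pi$, composed with an automorphism of $G$, or multiplied by a homomorphism $\pi\to Z$. We call the automorphisms of $X(\Sigma,G)$ generated by these operations \emph{standard}. For the moduli spaces which depend on a complex structure on $\Sigma$, automorphism groups were determined by Kouvidakis--Pantev \cite{KP} (vector bundles), Fringuelli \cite{Fr} (principal bundles) and Baraglia \cite{Ba} (Higgs bundles). For character varieties, Baraglia, Biswas and Schaposnik \cite{BBS} treated the group $\C^*$ and posed the case of noncommutative reductive groups as an open problem. In \cite{MS}, answering a question of Souto, March\'e and Simon showed that all automorphisms of $X(\Sigma,SL_2)$ are standard. Their theorem has since been applied in \cite{BLS} and \cite{Xu}. For $SL_2$ and punctured surfaces there are results of El'-Huti \cite{El} and Kim \cite{Ki}.

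Here we consider groups of higher rank, for which we know of no earlier case in the literature. The proof in \cite{MS} rests on two features of $SL_2$. Multicurves give a basis of the coordinate ring, and a valuation gives an action of $\pi$ on a tree. In higher rank multicurves no longer span the coordinate ring. A valuation now gives an action on a building of dimension at least two, and such an action need not single out any curve on $\Sigma$. We prove:

\begin{thm}\label{intro}
Let $\Sigma$ be a closed oriented surface of genus at least $3$. Let $G$ be a simply connected simple complex group of type $A_{2n-1}$, $B_n$, $C_n$ $(n\geq 2)$, $D_n$ $(n\geq 4)$, $F_4$, $E_7$ or $E_8$. Then the group of automorphisms of the algebraic variety $X(\Sigma,G)$ is
\[
H^1(\Sigma,Z)\rtimes\big(\Mod^{\pm}(\Sigma)\times\Out(G)\big).
\]

Moreover, let $\Sigma'$ be a closed oriented surface of genus at least $3$ and $G'$ a simply connected simple complex group of rank at least $2$, of any type. If $X(\Sigma',G')\cong X(\Sigma,G)$, then $\Sigma'\cong\Sigma$ and $G'\cong G$.
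\end{thm}

The automorphisms are not assumed to respect Goldman's symplectic form. The first assertion passes to the quotients of $G$, for instance to $SO_n$ (Corollary \ref{isogeny}). The types $A_{2n}$, $E_6$ and $G_2$ are not covered, for the reason given in Remark \ref{missing}.

We now outline the proof. Bending a generic representation along a simple closed curve \cite{Go,JM} sweeps out an algebraic torus in $X=X(\Sigma,G)$. In Sections \ref{torus} and \ref{permute} we show, for all types, that an automorphism which permutes these tori is standard. As in \cite{MS}, this uses Ivanov's theorem, and the curves will be found from actions on trees. To obtain a tree in higher rank we observe that $X$ is also the character variety of every inner form of $G$. For the types listed above there is an inner form of relative rank one, and its Bruhat--Tits building is a tree. Generic representations into this form exist near the trivial character. It is not clear that an arbitrary automorphism $\phi$ sends them to representations into the same form. In Section \ref{torsors} we prove this for the conjugate by $\phi$ of a suitable power of a Dehn twist. In Section \ref{tree} we conclude that this conjugate permutes the tori, and hence is standard. In Section \ref{final} we deduce that $\phi$ itself is standard.

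\section*{Notations and Conventions}

\begin{itemize}
\item All fields contain $\C$, and representation spaces carry their reduced structure.
\item $\Sigma$ is a closed oriented surface of genus $g\geq 3$. A \emph{curve} is an isotopy class of essential simple closed curves. We orient it and regard it as an element of $\pi$ when necessary. A \emph{multicurve} is a possibly empty set of distinct disjoint curves.
\item $G$ is simply connected and simple of rank $r\geq 2$, with Lie algebra $\g$, maximal torus $T$ and Weyl group $W$. We regard $\Gad=G/Z$ as a closed subset of $\End(\g)$. We call $G$ \emph{admissible} if its type is listed in Theorem \ref{intro}. Admissibility is assumed only where we say so.
\item Since $G$ is simply connected, the coroots are primitive cocharacters of $T$, and the centraliser of a regular semisimple element is a maximal torus.
\item We put $R=\Hom(\pi,G)$ and $X=X(\Sigma,G)$. The character of $\rho$ is $[\rho]$, and $o\in X$ is the trivial character.
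\item $F$ is the function field of $X$. A point $x\in X(K)$ is \emph{generic} if it lies over the generic point of $X$. A representation is generic if its character is.
\end{itemize}

\section{Basic definitions and results}

The varieties $R$ and $X$ are irreducible and normal, and $\dim X=(2g-2)\dim G$ (\cite{Li}, \cite{HSS}).

\begin{defe}
A representation of a finitely generated group into $G$ is \emph{good} if its image lies in no proper parabolic subgroup and has centraliser $Z$. We denote by $U\subset X$ the set of characters of good representations of $\pi$.
\end{defe}

For $\pi$ and for free groups, the good representations form a smooth open set. It is a $\Gad$-torsor over a smooth open subset of the character variety, whose tangent spaces are the groups $H^1$ with coefficients in $\g$ (see \cite{JM}).

\begin{rema}\label{smooth}
The set $U$ is the smooth locus of $X$ (see \cite{HSS}), so every automorphism of $X$ preserves $U$. We recall the reason. Suppose $\rho$ has closed orbit and stabiliser $H\neq Z$. The subalgebra $\g^H$ is proper, so it has codimension at least $r$, and its $\pi$-invariants have dimension at most $r$. Hence $\dim H^1(\pi,\g^H)\leq\dim X-(2g-4)r\leq \dim X-2$. This number bounds both the dimension of the Luna stratum of $[\rho]$ and the rank at $[\rho]$ of Goldman's Poisson bracket. On the smooth locus a generically nondegenerate bracket can degenerate only along a divisor. So $[\rho]$ is singular.
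\end{rema}

\begin{defe}\label{bend}
Let $\delta$ be a curve, $\rho$ a representation and $s$ an element commuting with $\rho(\delta)$. The \emph{bending} $\rho_s$ is obtained by cutting the local system along $\delta$ and regluing by $s$. If $\delta$ separates, we conjugate $\rho$ by $s$ on one side. If not, we multiply the image of the stable letter of the HNN decomposition by $s$. In both cases $\rho_s(\delta)=\rho(\delta)$. The Dehn twist about $\delta$, in a suitable direction, acts on $X$ by $\tau_\delta[\rho]=[\rho_{\rho(\delta)}]$.
\end{defe}

Let $C$ be a multicurve and let $\Sigma_i$ be the components of $\Sigma\setminus C$. We write
\[
\res_C:X\longrightarrow\prod_i\Hom(\pi_1\Sigma_i,G)/\!\!/G
\]
for the restriction map. Call $\rho$ \emph{general for $C$} if it is good on every $\Sigma_i$ and $\rho(\delta)$ is regular semisimple for all $\delta\in C$. A \emph{Fuchsian} representation is a lift to $SL_2(\mathbb R)$ of the holonomy of a hyperbolic metric, composed with a principal homomorphism $SL_2\to G$. It is general for every $C$. The condition is open, so generic representations are general for every $C$ too.

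\begin{lema}\label{orbit}
Let $\rho$ be general for $C$, over an algebraically closed field, and put $x=[\rho]$. Let $O_C(x)$ be the fibre of $\res_C$ through $x$. Then $O_C(x)\subset U$, and bending identifies $O_C(x)$ with the quotient of the torus $\prod_{\delta\in C}Z_G(\rho(\delta))$ by a finite subgroup. This subgroup is trivial if $C$ is a single nonseparating curve.
\end{lema}

\begin{proof}
A good representation is determined up to conjugacy by its character. So every point of the fibre is obtained by regluing the restrictions of $\rho$, and it is good. Two regluings are isomorphic exactly when they differ by automorphisms of the pieces, that is, by an element of $Z$ on each $\Sigma_i$. This gives the finite subgroup and a bijection from the quotient torus to the fibre. Since $H^0(\Sigma_i,\g)=0$, the Mayer--Vietoris sequence reads
\[
0\to\bigoplus_{\delta\in C}H^0(\delta,\g)\to H^1(\Sigma,\g)\to\bigoplus_iH^1(\Sigma_i,\g).
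\]
The two maps are the differentials of bending and of $\res_C$. Hence the fibre is smooth and the bijection is \'etale, so it is an isomorphism.
\end{proof}

A morphism of tori which preserves the origin is a homomorphism. Consequently, if $x\in X(K)$ is generic, then $O_C(x)$ is a torus defined over $K$ with origin $x$. It is the almost direct product of the $K$-subtori $O_\delta(x)$, $\delta\in C$.

\begin{lema}\label{fold}
For every curve $\delta$ there is a homomorphism $q$ from $\pi$ to the free group $\langle a,b\rangle$ which sends $\delta$ to $[a,b]$ and is surjective on the fundamental group of each component of $\Sigma\setminus\delta$. For separating curves this also holds in genus $2$.
\end{lema}

\begin{proof}
Use standard generators $a_i,b_i$. If $\delta=a_1$, send $a_1,a_2,a_3$ to $[a,b],a,b$. If $\delta=\prod_{i\leq h}[a_i,b_i]$, send $a_1,b_1,a_g,b_g$ to $a,b,b,a$. Send the other generators to $1$.
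\end{proof}

\subsection*{Inner forms}
Let $A$ be a $\C$-algebra, $P$ a $\Gad$-torsor over $A$, and $G_P$ the twist of $G$ by $P$. A representation $\pi\to G_P(A)$ is the same thing as an equivariant map $P\to R$, so it has a character in $X(A)$. For $x\in U(A)$ let $P_x$ be the pull-back by $x$ of the torsor of good representations. Then $x$ is the character of a representation $\pi\to G_P(A)$ if and only if $P\cong P_x$.

The \emph{$k$-rank} of a semisimple $k$-group is the dimension of a maximal split torus. It does not change on passing from $k$ to $k(t)$ or $k((t))$, because the varieties of parabolic subgroups are projective.

\begin{lema}\label{rankone}
If $G$ is admissible, there are a field $k$ and a $\Gad$-torsor $P$ over $k$ such that $G_P$ has $k$-rank one.
\end{lema}

\begin{proof}
For the classical types let $k$ be the field of iterated Laurent series over $\C$ in enough variables $t_1,t_2,\dots$, and let $\mathbb H$ denote a hyperbolic plane. For $A_{2n-1}$ take $SL_2(D)$, where $D$ is the symbol division algebra $(t_1,t_2)$ of degree $n$. For $B_n$ and $D_n$ take the spin groups of
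\[
\mathbb H\perp\langle t_1,\dots,t_{2n-1}\rangle\quad\text{and}\quad \mathbb H\perp\langle t_1,\dots,t_{2n-3},\,t_1\cdots t_{2n-3}\rangle .
\]
The second form has trivial discriminant, so its spin group is inner. For $C_n$ take the group of the hermitian form $\mathbb H\perp\langle t_3,\dots,t_n\rangle$ over the quaternion algebra $(t_1,t_2)$. The diagonal parts of these forms are anisotropic by Springer's theorem.

By Tits \cite{Ti}, a split simply connected group of type $B_3$, $E_6$ or $E_7$ has a torsor, over some extension of any given field, by which it twists to an anisotropic group. These groups are the derived groups of maximal Levi subgroups of $F_4$, $E_7$ and $E_8$ respectively. Twisting the larger group by the induced torsor gives a group of rank one.
\end{proof}

\section{The torus associated to a simple closed curve}\label{torus}

In this section we show that the tori $O_\delta(x)$ determine the curves $\delta$ and detect their disjointness. Let $R_\delta\subset R$ be the set of $\rho$ such that $\rho(\delta)\in T$ and the restriction of $\rho$ to each component of $\Sigma\setminus\delta$ has finite centraliser. The normaliser $N(T)$ acts on $R_\delta$ by conjugation, and $T$ also acts on it by bending.

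\begin{lema}\label{irred}
The variety $R_\delta$ is irreducible, and $\rho\mapsto\rho(\delta)$ is a smooth morphism $R_\delta\to T$.
\end{lema}

\begin{proof}
At a point of $R_\delta$ we have $H^2(\Sigma,\g)=0$ and $H^2(\Sigma,\delta;\g)=H_0(\Sigma\setminus\delta,\g)=0$. So $R$ is smooth there, and evaluation at $\delta$ is a submersion $R\to G$. This gives the second assertion. In particular the connected components of $R_\delta$ are irreducible and dominate $T$. Let $R_\delta^{\rm reg}$ be the part where $\rho(\delta)$ is regular. Then $G\times^{N(T)}R_\delta^{\rm reg}$ is open in the irreducible variety $R$, so $W$ permutes the components transitively. It is enough to find one component which is stable under $W$.

Let $n\in N(T)$ represent a Coxeter element $c$. Let $T'\subset T$ be the set of elements on which at most one pair $\pm\beta$ of roots is trivial. Its complement has codimension at least two. The orbits of $c$ on the roots have length the Coxeter number, which is at least $3$, so $c\beta\neq\pm\beta$. Hence for $t\in T'$ a vector of $\g$ fixed by $t$ and $n$ lies in $\operatorname{Lie}(T)^c=0$. With $q$ as in Lemma \ref{fold}, the assignment $a\mapsto n$, $b\mapsto t$ therefore defines a family in $R_\delta$ parametrised by $T'$. It lies in a single component $Y$.

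The map $t\mapsto[n,t]$ is an isogeny of $T$. So for each root $\alpha$ there is $\rho\in Y$ with $\alpha(\rho(\delta))=1$. The subgroup $SL_2$ attached to $\alpha$ centralises $\rho(\delta)$, is connected, and contains a representative of the reflection $s_\alpha$. Thus $s_\alpha Y=Y$.
\end{proof}

Let $x\in X(F)$ be the generic point. Choose $\rho\in R_\delta(\bar F)$ with character $x$ and put $\lambda=\rho(\delta)$. By Lemma \ref{irred}, $\lambda$ lies over the generic point of $T$, and $F_\delta:=F(\lambda)$ is a Galois extension of $F$ with group $W$. If $\sigma\in\operatorname{Gal}(\bar F/F)$ sends $\lambda$ to $w\lambda$, then $\sigma\rho$ is the conjugate of $\rho$ by a representative of $w$, and so
\begin{equation}\label{galois}
\sigma[\rho_s]=[\rho_{w^{-1}\sigma(s)}],\qquad s\in T(\bar F).
\end{equation}
Therefore $F_\delta$ is the splitting field of $O_\delta(x)$, and the Galois group acts on the rational cocharacters of this torus through the reflection representation of $W$. In particular $O_\delta(x)$ has no nontrivial proper $F$-subtorus.

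\begin{defe}
We denote by $B_\delta\subset U$ the closed set over which the normalisation of $U$ in $F_\delta$ is not \'etale.
\end{defe}

Over the open set where $\rho(\delta)$ is regular semisimple, this normalisation is the pull-back of $T\to T/W$, and it is \'etale.

\begin{lema}\label{distinct}
If $\delta$ and $\eta$ are distinct disjoint curves, then $F_\delta\neq F_\eta$.
\end{lema}

\begin{proof}
Let $K=\C((\e))$ and choose a pants decomposition containing $\delta$ and $\eta$. Assign the trace $2+\e$ to $\eta$ and the trace $3$ to the other curves. Each pair of pants has a boundary with trace $3=\zeta+\zeta^{-1}$, where $\zeta\in\C$. If the other two traces are $y$ and $z$, the matrices
$\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&\zeta\\-\zeta^{-1}&z\end{smallmatrix}\right)$
give a representation of the pair of pants with the assigned traces. Norms from quadratic extensions of $K$ are surjective, so elements of $SL_2(K)$ with the same trace $\neq\pm2$ are conjugate. Hence the pieces glue to a representation $\pi\to SL_2(K)$. It is Zariski dense, already on a pair of pants with traces $(3,3,3)$.

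Composing with a principal homomorphism we get a point of $U(K)$ at which $\delta$ and $\eta$ are regular semisimple. The $W$-cover attached to $\delta$ is trivial at this point. The one attached to $\eta$ is not, because the ratio of the eigenvalues of a matrix of trace $2+\e$ does not lie in $K$. So the two covers are not isomorphic.
\end{proof}

\begin{lema}\label{cross}
Two curves $\delta$ and $\eta$ have intersection number zero if and only if $O_\delta(x)\cap B_\eta=\emptyset$.
\end{lema}

\begin{proof}
If the intersection number is zero, bending along $\delta$ does not change the conjugacy class of $\rho(\eta)$, which is regular semisimple.

Conversely suppose that $O_\delta(x)$ misses $B_\eta$. The normalisation of $U$ in $F_\eta$ maps to $T$, and over the torus $O_\delta(x)_{\bar F}$ it is a finite \'etale cover. Such a cover is split by an isogeny, and a morphism of tori is a translate of a homomorphism. Hence there are $m\geq1$, characters $\chi_j$ of $T$ and constants $c_j\in\bar F$ with
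\[
\det\big(z-\Ad\rho_{s^m}(\eta)\big)=\prod_j\big(z-c_j\chi_j(s)\big),\qquad s\in T .
\]
The $c_j$ are the roots of the left side at $s=1$. So, for fixed $m$ and $\chi_j$, the existence of such constants is a closed condition on $\rho\in R_\delta$. It is invariant under conjugation by $T$, and by Lemma \ref{irred} it holds on all of $R_\delta$.

Apply this to a Fuchsian representation and the Fenchel--Nielsen twist along $\delta$ by time $u\in\mathbb R$. If $\ell(u)$ is the length of $\eta$, then $e^{\ell(u)}$ is one of the eigenvalues above. Since $\ell$ is real analytic, it must be an affine function of $u$. It is positive, so it is constant. If $\eta$ crossed $\delta$, it would be unbounded.
\end{proof}

\begin{defe}
Let $X'=X(\Sigma',G')$ be a second character variety satisfying our conventions, possibly $X$ itself. An isomorphism $\phi:X'\to X$ \emph{carries} a curve $\gamma$ to a curve $\delta$ if $\phi(O_\gamma(x))=O_\delta(\phi x)$ for the generic point $x$ of $X'$.
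\end{defe}

In this case $\phi$ identifies the splitting fields, so $\phi(B_\gamma)=B_\delta$. By Lemmas \ref{distinct} and \ref{cross}, $\delta$ is determined by $\gamma$, and two curves are disjoint if and only if the curves to which they are carried are disjoint.

\begin{prop}\label{single}
If $\phi(O_\gamma(x))\subset O_C(\phi x)$ for some multicurve $C$, then $\phi$ carries $\gamma$ to a component of $C$.
\end{prop}

\begin{proof}
The map $\phi$ is an injective homomorphism of tori defined over the function field. The rational cocharacter space of the source is an irreducible Galois module. That of the target is the direct sum of the irreducible modules attached to the curves of $C$. By Lemma \ref{distinct} these have different kernels, so they are pairwise non-isomorphic. Hence the image is one of the summands.
\end{proof}

\section{Automorphisms which permute the tori}\label{permute}

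We first show that a generic representation is recognised, among generic ones, from its values on nonseparating curves. For Hitchin representations in $PSL_n(\mathbb R)$, results of this kind are due to Bridgeman, Canary and Labourie \cite{BCL}.

Let $\delta$ and $\kappa$ be nonseparating curves which together cut $\Sigma$ into a piece $\Sigma_1$ of genus one and a piece $\Sigma_2$ of genus $g-2\geq1$. Fix points $p\in\delta$ and $p'\in\kappa$. Let $\mathcal A_1$ be the set of homotopy classes of simple arcs in $\Sigma_1$ from $p$ to $p'$, and $\mathcal A_2$ the same for arcs in $\Sigma_2$ from $p'$ to $p$. After trivialising the fibres at $p$ and $p'$, a $\Gad$-local system $\rho$ has a holonomy $\rho(u)\in\Gad$ along each of these arcs.

\begin{lema}\label{arcs}
Let $\rho$ be the adjoint of a generic representation. Then $\rho(\mathcal A_1)$ and $\rho(\mathcal A_2)$ are Zariski dense in $\Gad$. So is the image of the fundamental group of any one-holed torus in $\Sigma$.
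\end{lema}

\begin{proof}
Fix $u_0\in\mathcal A_1$ and consider the loops $uu_0^{-1}$, $u\in\mathcal A_1$. Let $E\subset\C[\Gad]$ be a finite-dimensional subspace stable under conjugation. The condition that no nonzero element of $E$ vanishes on all the $\rho(uu_0^{-1})$ is open and conjugation invariant on $R$. So it suffices to find one representation for which these elements are dense.

Pinch $\delta$ and separate the two branches. This gives a closed surface of genus $g-1$ on which $\kappa$ separates. By Lemma \ref{fold}, there is a representation $\rho_0$ of $\pi$ which kills $\delta$ and has dense image on both $\Sigma_1$ and $\Sigma_2$. Cap off $\delta$ in $\Sigma_1$ by a disc and push this disc around a loop $w$. The result is a homeomorphism of $\Sigma_1$ which takes $u_0$ to a simple arc, homotopic in the capped surface to $w^{\pm1}u_0$. Hence the elements $\rho_0(uu_0^{-1})$ fill out $\rho_0(\pi_1\Sigma_1)$. The same argument applies to $\mathcal A_2$. The last assertion follows in the same way from Lemma \ref{fold}.
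\end{proof}

\begin{prop}\label{spectrum}
Let $\rho,\rho':\pi\to\Gad(\bar F)$ be the adjoints of two generic representations. Suppose that $\rho(\eta)$ and $\rho'(\eta)$ have the same characteristic polynomial on $\g$ for every nonseparating curve $\eta$. Then $\rho'=\beta\circ\rho$ for an automorphism $\beta$ of the group $\Gad$ over $\bar F$.
\end{prop}

\begin{proof}
As $\bar F$ is abstractly isomorphic to $\C$, we may use complex differential geometry.

\emph{Step 1.} Let $M_i\subset\End(\g)\oplus\End(\g)$ be the span of the pairs $(\rho(u),\rho'(u))$, $u\in\mathcal A_i$. By Lemma \ref{arcs} and Burnside's theorem, $M_i$ surjects onto both summands. For $u\in\mathcal A_1$ and $v\in\mathcal A_2$, the loop $uv$ is simple and meets $\delta$ once, so it is nonseparating. Hence $M_1$ and $M_2$ are orthogonal for the nondegenerate pairing $\tr(m_1m_2)-\tr(m_1'm_2')$. Counting dimensions, each $M_i$ is the graph of a linear bijection $f_i$ of $\End(\g)$. By density $f_i(\Gad)=\Gad$, and $f_1(h)f_2(k)$ has the same characteristic polynomial as $hk$ for all $h,k\in\Gad$.

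\emph{Step 2.} We show that $f_1$ is an isometry of the bi-invariant holomorphic metric on $\Gad$ given by the Killing form. Fix $h$. The automorphism $h'\mapsto f_1(h')f_2(h^{-1})$ of the variety $\Gad$ pulls back the function $\tr$ to $h'\mapsto\tr(h'h^{-1})$. The latter is critical at $h$. So $y=f_1(h)f_2(h^{-1})$ is a critical point of $\tr$, and it is unipotent by Step 1. Suppose $y=\exp(\ad e)$ with $e\neq0$, and let $e^-$ be the opposite nilpotent in an $\mathfrak{sl}_2$-triple. Then $\tr(\ad e^-\cdot y)=\tr(\ad e^-\ad e)\neq0$, a contradiction. So $y=1$. The Hessian of $\tr$ at $1$ is the Killing form, and comparing Hessians shows that $df_1$ is an isometry at $h$.

\emph{Step 3.} The differential $l$ of $f_1(1)^{-1}f_1$ at $1$ preserves the curvature tensor, hence the triple product $[[\xi_1,\xi_2],\xi_3]$. So $l$ normalises $\ad\g$ and induces an automorphism $\beta_0$ of $\g$. By Schur's lemma $\beta_0^{-1}l$ is a scalar, which must be $\pm1$. An isometry is determined by its $1$-jet at a point, so $f_1(h)=c\,\beta_0(h)^{\pm1}$ with $c=f_1(1)$. Twisting about the boundary shows that $\delta u\in\mathcal A_1$ whenever $u\in\mathcal A_1$. Thus $f_1(\rho(\delta)h)=\rho'(\delta)f_1(h)$ for all $h$. With the exponent $-1$ this would say that all conjugates of $\rho(\delta)$ coincide, which is false. So the exponent is $+1$.

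\emph{Step 4.} Put $\beta=c\beta_0(\cdot)c^{-1}$. Then $\rho'=\beta\rho$ on all the loops $uu_0^{-1}$. These generate $\pi_1(\Sigma_1,p)$. Indeed, this group is generated by $\delta$ and by two simple loops $w$ meeting $u_0$ only at $p$, and for each such $w$ one of $wu_0$, $w^{-1}u_0$ is homotopic to a simple arc.

Now take standard generators $a_i,b_i$ of $\pi$. For each generator $w$ other than $a_1,b_1$, the subgroup $\langle a_1,b_1,w\rangle$ is the fundamental group of a subsurface of the type $\Sigma_1$. We obtain an automorphism $\beta_w$ with $\rho'=\beta_w\rho$ on this subgroup. By Lemma \ref{arcs} the group $\rho\langle a_1,b_1\rangle$ is dense, so $\beta_w$ does not depend on $w$.
\end{proof}

\begin{rema}\label{roots}
An automorphism $\iota$ of $T$ which normalises $W$ permutes the reflections. The coroots $\pm\alpha^\vee$ are the primitive cocharacters negated by $s_\alpha$, so $\iota$ permutes the coroots. Since $s_\alpha$ and $\alpha^\vee$ determine $\alpha$, it also permutes the roots. The same holds for an isomorphism between the maximal tori of two simply connected groups which matches their Weyl groups.
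\end{rema}

\begin{thm}\label{standard}
Let $\phi\in\Aut(X)$. If $\phi$ and $\phi^{-1}$ carry every curve to a curve, then $\phi$ is standard.
\end{thm}

\begin{proof}
The induced bijection of the set of curves preserves disjointness in both directions. By Ivanov's theorem \cite{Iv}, such a bijection comes from $\Mod^{\pm}(\Sigma)$. So we may assume that $\phi$ carries every curve to itself.

Let $x$ be the generic point and $\delta$ a nonseparating curve. Choose $\rho,\rho'\in R_\delta(\bar F)$ with characters $x$ and $\phi x$, and put $\lambda=\rho(\delta)$, $\lambda'=\rho'(\delta)$. By Lemma \ref{orbit}, $\phi[\rho_s]=[\rho'_{\iota(s)}]$ for an automorphism $\iota$ of $T$. It intertwines the two Galois actions, so it normalises $W$.

Consider $\theta=\tau_\delta^{-1}\phi^{-1}\tau_\delta\phi$. It acts on $O_\delta(x)=T$ as translation by $z=\iota^{-1}(\lambda')\lambda^{-1}$, and it carries every curve to itself. Choose $\eta$ crossing $\delta$. Then translation by $z$ preserves $O_\delta(x)\cap B_\eta$, which is a proper closed subset defined over $F$ and is nonempty by Lemma \ref{cross}. The stabiliser of this subset is a proper $F$-subgroup of $O_\delta(x)$, hence finite. So $z$ has finite order, and $z\in T(\C)$. The point $\theta x=[\rho_z]$ is $F$-rational, so $z$ is fixed by $W$, by \eqref{galois}. Thus $\alpha^\vee(\alpha(z))=1$ for all roots $\alpha$, that is, $z\in Z$.

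We have shown that $\lambda'=\iota(z\lambda)$. By Remark \ref{roots}, $\Ad\lambda$ and $\Ad\lambda'$ have the same characteristic polynomial. This holds for every nonseparating $\delta$, so Proposition \ref{spectrum} applies. Up to conjugation, $\rho'$ is therefore obtained from $\rho$ by a diagram automorphism of $G$ and a homomorphism $\pi\to Z$. Hence $\phi$ agrees with a standard automorphism at the generic point, and so everywhere.
\end{proof}

\section{Torsors near the trivial character}\label{torsors}

We use the following three results on torsors.
\begin{enumerate}
\item There is a finite subgroup $S\subset\Gad(\C)$ such that $H^1(K,S)\to H^1(K,\Gad)$ is surjective for every field $K\supset\C$ \cite[Theorem 1.1]{CGR}.
\item Every $\Gad$-torsor over the affine line over a field $K$ of characteristic zero comes from $K$ \cite{RR}.
\item A $\Gad$-torsor on the punctured spectrum of a regular local ring of dimension two extends over the closed point \cite[Th\'eor\`eme 6.13]{CTS}.
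\end{enumerate}
The next lemma is a standard consequence of them.

\begin{lema}\label{constant}
Let $k$ be a field.
\begin{enumerate}
\item[(a)] A $\Gad$-torsor over $k[t,t^{-1}]$ comes from $k$ after pull-back by $t\mapsto t^m$, for some $m\geq1$. In particular its fibres at the points of $\C^*$ are isomorphic.
\item[(b)] A $\Gad$-torsor over $k[[\e,u]][1/\e]$ comes from $k$ after adjoining a root of $\e$.
\end{enumerate}
\end{lema}

\begin{proof}
By (1), over the fraction field the torsor is induced from an $S$-torsor. Adjoin an $m$-th root of $t$, respectively $\e$, with $m=|S|$. By Abhyankar's lemma the $S$-torsor becomes unramified along $t=0$, respectively $\e=0$. So the given torsor extends over the generic point of this divisor. In case (a) we get a torsor on the affine line and apply (2). In case (b) it extends to $k[[\e^{1/m},u]]$ by (3). By Hensel's lemma it is then the pull-back of its closed fibre.
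\end{proof}

\begin{defe}
An automorphism $\psi$ of $X$ \emph{preserves forms at $o$} if the following holds. Let $k$ be a field and let $x\in X(k[[\e]])$ reduce to $o$ and be generic as a point of $X(k((\e)))$. Then $P_x$ and $P_{\psi x}$ are isomorphic over $k((\e^{1/m}))$ for some $m$.
\end{defe}

\begin{prop}\label{forms}
Let $\phi\in\Aut(X)$ and let $\gamma$ be a curve. There is $N\geq1$ such that $\psi=\phi\tau_\gamma^{N}\phi^{-1}$ and $\psi^{-1}$ preserve forms at $o$.
\end{prop}

\begin{proof}
Choose $t_0\in T(\C)$ representing the class in $T/W$ of the value on $\gamma$ of the character $\phi^{-1}(o)$. The values $\chi(t_0)$, for $\chi$ a character of $T$, form a finitely generated subgroup $\Gamma\subset\C^*$. Let $N$ be the order of its torsion subgroup.

Let $x$ be as in the definition and put $K=k((\e))$. The generic point $y=\phi^{-1}x$ is the character of a representation $\rho:\pi\to G_{P_y}(K)$. The centraliser $\bT$ of $\lambda=\rho(\gamma)$ is a $K$-torus. By Remark \ref{smooth}, $s\mapsto\phi[\rho_s]$ is a morphism $\bT\to U$, and so it defines a torsor $Q$ over $\bT$. Its fibres at $1$ and $\lambda^N$ are $P_x$ and $P_{\psi x}$. We shall join these two points by split multiplicative groups and one formal disc.

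The image of $\lambda$ in $T/W$ is a $k[[\e]]$-point which reduces to the class of $t_0$. So for each character $\chi$ of $\bT_{\bar K}$, the element $\chi(\lambda)\in\bar K$ is a unit, and the residues of these units form the group $\Gamma$. Define $\lambda_0\in\bT(\bar K)$ by letting $\chi(\lambda_0)\in\C^*$ be the residue of $\chi(\lambda)$. An element $\sigma\in\operatorname{Gal}(\bar K/K)$ preserves the valuation and fixes $\C$, and $(\sigma\chi)(\lambda)=\sigma(\chi(\lambda))$. Hence
\[
(\sigma\chi)(\lambda_0)=\chi(\lambda_0)=\sigma(\chi(\lambda_0)).
\]
This shows that $\lambda_0\in\bT(K)$. It also shows that the Galois group acts trivially on the character group $\Gamma$ of the closed subgroup generated by $\lambda_0$. The identity component of this subgroup is thus a split torus, and it contains $\lambda_0^N$. So $\lambda_0^N=\prod_j\nu_j(c_j)$ with $K$-cocharacters $\nu_j:\Gm\to\bT$ and $c_j\in\C^*$. Put $\lambda_1=(\lambda\lambda_0^{-1})^N$. Applying Lemma \ref{constant}(a) over $K$ once for each $j$, we get $Q_{\lambda^N}\cong Q_{\lambda_1}$.

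All the $\chi(\lambda_1)$ have residue $1$. After replacing $\e$ by a root, we may assume that all the elements $\e^{-1}\log\chi(\lambda_1)$ are integral. The homomorphism
\[
\chi\longmapsto\exp\big(u\,\e^{-1}\log\chi(\lambda_1)\big)
\]
takes values in the units of $\mathcal O_{K'}[[u]]$, where $K'$ is a finite Galois splitting field of $\bT$, and it is Galois equivariant. So it is a point of $\bT$ over $k[[\e,u]][1/\e]$. It equals $1$ at $u=0$ and $\lambda_1$ at $u=\e$. By Lemma \ref{constant}(b), $Q_1\cong Q_{\lambda_1}$ after adjoining a further root of $\e$. This proves the assertion for $\psi$. For $\psi^{-1}$ replace $N$ by $-N$.
\end{proof}

\section{Degeneration to a tree}\label{tree}

In this section $G$ is admissible.

\begin{lema}\label{point}
Let $\delta$ be a curve. There are a field $k$, an inner form $\bG=G_P$ of $k$-rank one, and a generic representation $\rho:\pi\to\bG(k[[\e]])$ with the following properties. It is trivial modulo $\e$, and $\rho(\delta)$ commutes with a nontrivial cocharacter $\nu:\Gm\to\bG$ defined over $k((\e))$.
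\end{lema}

\begin{proof}
Let $\bG$ over $k_0$ be given by Lemma \ref{rankone}. Put $k=k_0(u_1,\dots,u_d)$, where $d=\dim R$, and put $K_0=k_0((\e))\subset K=k((\e))$. We use the $\e$-adic topology.

Since $\bG$ is isotropic, the Jacobson--Morozov theorem gives a nontrivial homomorphism $SL_2\to\bG$ over $k_0$. The commutator of $\left(\begin{smallmatrix}1&\e\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\ \e&1\end{smallmatrix}\right)$ has trace $2+\e^4$. Its eigenvalues lie in $K_0$ and have infinite order. Let $a_0,b_0\in\bG(K_0)$ be the images of the two matrices. Then $[a_0,b_0]$ generates a dense subgroup of a one-dimensional split torus. Let $L$ be the centraliser of this torus. The map $\bG\times L\to\bG$, $(h,l)\mapsto hlh^{-1}$, is smooth at $(1,[a_0,b_0])$. So every element of $\bG(K)$ close to $[a_0,b_0]$ is conjugate under $\bG(K)$ to an element of $L(K)$, and hence commutes with a nontrivial cocharacter.

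Let $\rho_0$ be the composite of the homomorphism $q$ of Lemma \ref{fold} with $a\mapsto a_0$, $b\mapsto b_0$. All representations in some open neighbourhood $\Omega\subset\Hom(\pi,\bG(K))$ of $\rho_0$ have the required properties, except perhaps genericity. The good pairs form a dense Zariski open subset of $\bG\times\bG$. So by perturbing $(a_0,b_0)$ we find a good $K_0$-point $\rho_1\in\Omega$. It is a smooth point of the geometrically irreducible variety $\Hom(\pi,\bG)$. Choose \'etale coordinates over $K_0$ centred at $\rho_1$. For large $M$ there is a point $\rho\in\Omega$ with coordinates $(\e^Mu_1,\dots,\e^Mu_d)$. The $u_j$ are algebraically independent over $K_0$, so $\rho$ is generic.
\end{proof}

\begin{prop}\label{carry}
If $\psi\in\Aut(X)$ preserves forms at $o$, then $\psi$ carries every curve to a curve.
\end{prop}

\begin{proof}
Fix $\delta$ and take $\bG=G_P$, $\rho$ and $\nu$ from Lemma \ref{point}. By hypothesis $P_{\psi[\rho]}\cong P$ over a field $k'=k((\e^{1/m}))$. Consider the morphism
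\[
\Gm\longrightarrow U,\qquad t\longmapsto\psi[\rho_{\nu(t)}],
\]
defined over $k'$. After replacing $\nu$ by a multiple, its torsor is constant by Lemma \ref{constant}(a). The fibre at $t=1$ is $P$. So this morphism is the character of a representation
\[
\rho':\pi\longrightarrow\bG\big(k'[t,t^{-1}]\big)\subset\bG\big(k'((t))\big).
\]

The group $\bG$ has rank one over $k'((t))$. Its building is therefore a tree, on which $\bG(k'((t)))$ acts with bounded stabilisers \cite{BT}. We apply the usual construction of Stallings (see \cite{CS}). Subdivide the tree, and map the universal cover of $\Sigma$ to it equivariantly and transversally to the midpoints of the edges. Take the preimage of the midpoints, project it to $\Sigma$, and discard null-homotopic and repeated components. We obtain a multicurve $C$ such that $\rho'(\pi_1\Sigma_i)$ fixes a vertex, and so is bounded, for each component $\Sigma_i$ of $\Sigma\setminus C$.

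Elements of a bounded subgroup have integral traces in any representation of $G$. The coordinate ring of $\Hom(\pi_1\Sigma_i,G)/\!\!/G$ is integral over the algebra generated by the traces in a faithful representation \cite{Vi}. Let $f\in\C[X]$ be the pull-back under $\res_C\circ\psi$ of any regular function. It follows that $f[\rho_{\nu(t)}]$ has no pole at $t=0$.

We claim that $f$ is invariant under all bendings along $\delta$. Decompose its pull-back to $R_\delta$ into weight vectors for the bending action of $T$, say $f=\sum_\chi f_\chi$. Each $f_\chi$ is invariant under conjugation by $T$. Conjugation by $N(T)$ shows that the set of $\chi$ with $f_\chi\neq0$ is stable under $W$. Over an algebraic closure of $k'$, conjugate $\rho$ into $R_\delta$. Then $\nu$ becomes a cocharacter of $T$. For every $j<0$ the function $\sum_{\langle\chi,\nu\rangle=j}f_\chi$ vanishes at $\rho$. Since $\rho$ is generic, Lemma \ref{irred} shows that this function vanishes identically. Its terms have distinct weights, so each of them vanishes.

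Thus $f_\chi\neq0$ implies $\langle w\chi,\nu\rangle\geq0$ for all $w\in W$. As $\sum_ww\chi=0$, all these numbers are zero. The orbit $W\nu$ spans the cocharacter space, so $\chi=0$. This proves the claim.

Hence $\res_C\circ\psi$ is constant on $O_\delta(x)$ for the generic point $x$. In other words $\psi(O_\delta(x))\subset O_C(\psi x)$, and Proposition \ref{single} finishes the proof.
\end{proof}

\section{Automorphism group and Torelli type theorem}\label{final}

\begin{lema}\label{growth}
Let $\phi:X'\to X$ be an isomorphism, where $X'=X(\Sigma',G')$, and let $\gamma$ be a curve on $\Sigma'$. If $\phi\tau_\gamma^N\phi^{-1}$ is standard for some $N\geq1$, then $\phi$ carries $\gamma$ to a curve.
\end{lema}

\begin{proof}
Replacing $N$ by a multiple, we may assume that $\psi=\phi\tau_\gamma^N\phi^{-1}$ is given by precomposition with an orientation preserving mapping class $\mu$. Under the $j$-th power of a Dehn twist, word lengths grow at most linearly in $j$. So along a $\tau_\gamma$-orbit in $X'(\C)$ every regular function grows at most exponentially. The same is then true along $\psi$-orbits in $X(\C)$.

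For a Fuchsian representation $\rho$ and a curve $\eta$ of length $\ell(\eta)$ we have $\tr\Ad\rho(\eta)\geq e^{\ell(\eta)}$. Hence $\ell(\mu^j\eta)=O(j)$ for every $\eta$, and $\mu$ has no pseudo-Anosov component. By the Nielsen--Thurston classification \cite{FM}, after enlarging $N$ again, $\mu$ is a product of powers of Dehn twists about a multicurve $C$. In particular $\res_C\circ\psi=\res_C$.

Let $x$ be the generic point of $X'$. Then $\res_C\circ\phi$ is constant on the $\tau_\gamma^N$-orbit of $x$. This orbit is Zariski dense in $O_\gamma(x)$, because $\tau_\gamma$ translates by a generic element of the maximal torus. Therefore $\phi(O_\gamma(x))\subset O_C(\phi x)$, and Proposition \ref{single} applies.
\end{proof}

\begin{thm}\label{main}
Let $\Sigma$ have genus at least $3$ and let $G$ be admissible. Then
\[
\Aut\big(X(\Sigma,G)\big)=H^1(\Sigma,Z)\rtimes\big(\Mod^{\pm}(\Sigma)\times\Out(G)\big).
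\]

If $\Sigma'$ has genus at least $3$, $G'$ is simply connected and simple of rank at least $2$, and $X(\Sigma',G')\cong X(\Sigma,G)$, then $\Sigma'\cong\Sigma$ and $G'\cong G$.
\end{thm}

\begin{proof}
Let $\phi\in\Aut(X)$ and let $\gamma$ be a curve. By Proposition \ref{forms}, some $\psi=\phi\tau_\gamma^N\phi^{-1}$ and its inverse preserve forms at $o$. By Proposition \ref{carry} they carry every curve to a curve, so $\psi$ is standard by Theorem \ref{standard}. By Lemma \ref{growth}, $\phi$ carries $\gamma$ to a curve. This holds for every $\gamma$, and also for $\phi^{-1}$. So $\phi$ is standard, again by Theorem \ref{standard}.

Suppose that an element of the semidirect product acts trivially on $X$. Its mapping class fixes every curve, so it is trivial since $g\geq3$. Evaluating at $o$ shows that its component in $H^1(\Sigma,Z)$ is trivial. Evaluating at a representation with dense image shows that its component in $\Out(G)$ is trivial. This proves the first assertion.

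Now let $\phi:X(\Sigma',G')\to X(\Sigma,G)$ be an isomorphism. By the first assertion and Lemma \ref{growth}, $\phi$ carries every curve on $\Sigma'$ to a curve on $\Sigma$. The resulting isomorphisms of tori are Galois equivariant, so the Weyl groups of $G'$ and $G$ are isomorphic as reflection groups. Hence $G'$ has the same type as $G$, up to exchanging $B_n$ and $C_n$. In particular $G'$ is admissible and $\dim G'=\dim G$. Comparing the dimensions of the character varieties gives $\Sigma'\cong\Sigma$.

Since $G'$ is admissible, $\phi^{-1}$ also carries curves to curves. By Ivanov's theorem the bijection between curves comes from a homeomorphism, so it preserves nonseparating curves. For such a curve, Lemma \ref{orbit} gives an isomorphism between the maximal tori of $G'$ and $G$ which matches the Weyl groups. By Remark \ref{roots} it is an isomorphism of root data. Therefore $G'\cong G$.
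\end{proof}

\begin{coro}\label{isogeny}
Let $G$ be admissible and let $Z_0\subset Z$ be a subgroup. Every automorphism of the component of the trivial character in $\Hom(\pi,G/Z_0)/\!\!/(G/Z_0)$ is induced by a standard automorphism of $X(\Sigma,G)$.
\end{coro}

\begin{proof}
We first note that $U$ is simply connected. By nonabelian Hodge theory \cite{Si}, it is homeomorphic to the smooth connected variety of stable $G$-Higgs bundles with automorphism group $Z$. The latter contains, as a Zariski open set, the cotangent bundle of the moduli space of regularly stable $G$-bundles. That moduli space is simply connected \cite{BMP}.

The component in question is $X/H$ with $H=H^1(\Sigma,Z_0)$. The group $H$ acts faithfully and preserves the symplectic form on $U$, so it acts freely outside a set of codimension at least two. By purity, $X\to X/H$ is \'etale over the smooth locus $V$ of $X/H$. The preimage of $V$ is an open subset of $U$ whose complement has codimension at least two, so it is the universal cover of $V$. An automorphism of $X/H$ therefore lifts to this cover. It extends to $X$, which is the normalisation of $X/H$ in $F$. Now apply Theorem \ref{main}.
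\end{proof}

\begin{rema}\label{missing}
Admissibility entered only through Lemma \ref{rankone}. By Tits' classification, groups of types $A_{2n}$, $E_6$ and $G_2$ have no inner form of rank one over any field. So Section \ref{tree} does not apply to them, and we do not determine their automorphism groups. Theorem \ref{standard}, Proposition \ref{forms} and Lemma \ref{growth} hold for these types as well.
\end{rema}

\begin{thebibliography}{99}

\bibitem{Ba} D. Baraglia, \emph{Classification of the automorphism and isometry groups of Higgs bundle moduli spaces}, Proc. Lond. Math. Soc. 112 (2016).

\bibitem{BBS} D. Baraglia, I. Biswas and L. P. Schaposnik, \emph{Automorphisms of $\C^*$ moduli spaces associated to a Riemann surface}, SIGMA 12 (2016).

\bibitem{BLS} L. Battista, N. Le Quellec and J. Souto, \emph{A theorem of Wolpert, and some variations}, arXiv:2607.12977.

\bibitem{BMP} I. Biswas, S. Mukhopadhyay and A. Paul, \emph{Fundamental groups of moduli of principal bundles on curves}, Geom. Dedicata 214 (2021).

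\bibitem{BCL} M. Bridgeman, R. Canary and F. Labourie, \emph{Simple length rigidity for Hitchin representations}, Adv. Math. 360 (2020).

\bibitem{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local I, II}, Publ. Math. IH\'ES 41 (1972) and 60 (1984).

\bibitem{CGR} V. Chernousov, P. Gille and Z. Reichstein, \emph{Resolving $G$-torsors by abelian base extensions}, J. Algebra 296 (2006).

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979).

\bibitem{CS} M. Culler and P. B. Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. 117 (1983).

\bibitem{El} M. H. El'-Huti, \emph{Cubic surfaces of Markov type}, Math. USSR Sbornik 22 (1974).

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

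\bibitem{Fr} R. Fringuelli, \emph{Automorphisms of moduli spaces of principal bundles over a smooth curve}, Internat. J. Math. 35 (2024).

\bibitem{Go} W. M. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem{HSS} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024).

\bibitem{Iv} N. V. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no. 14.

\bibitem{JM} D. Johnson and J. J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem{Ki} S. Y. Kim, \emph{Algebraic mapping class group rigidity}, arXiv:2508.09421.

\bibitem{KP} A. Kouvidakis and T. Pantev, \emph{The automorphism group of the moduli space of semi stable vector bundles}, Math. Ann. 302 (1995).

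\bibitem{Li} J. Li, \emph{The space of surface group representations}, Manuscripta Math. 78 (1993).

\bibitem{MS} J. March\'e and C.-L. Simon, \emph{Automorphisms of character varieties}, Ann. H. Lebesgue 4 (2021), 591--603.

\bibitem{RR} M. S. Raghunathan and A. Ramanathan, \emph{Principal bundles on the affine line}, Proc. Indian Acad. Sci. Math. Sci. 93 (1984).

\bibitem{Ro} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, 1971.

\bibitem{Si} C. T. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\bibitem{Ti} J. Tits, \emph{Strongly inner anisotropic forms of simple algebraic groups}, J. Algebra 131 (1990).

\bibitem{Vi} E. B. Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory 6 (1996).

\bibitem{Xu} X. Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\C)$}, arXiv:2608.07350.

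\end{thebibliography}

\end{document}
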